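\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\bff}{\mathbf f}
\newcommand{\bw}{\mathbf w}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Uniform null controllability]{Uniform null controllability of the heat
equation in a locally periodic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a heat equation whose coefficients oscillate with a small period
$\e$, in a bounded domain of any dimension, controlled from an arbitrary open
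set. For bounded measurable microstructures we prove that the Lebeau--Robbiano
spectral inequality holds uniformly in $\e$ up to frequencies of order $1/\e$.
This range is optimal. When the conductivity is isotropic and $C^1$, or smooth
and periodic in the plane, we deduce that there are null controls bounded
independently of $\e$. This answers the multidimensional question left open by
L\'opez and Zuazua. The main tool is a Carleman estimate obtained by localizing
Bloch waves.

\medskip\noindent
{\bf Key words:} Homogenization, null controllability, Bloch waves, Carleman
estimates.

\smallskip\noindent
{\bf 2020 Mathematics Subject Classification:} 35B27, 93B05, 35K20.
\end{abstract}

\section{Introduction}

\noindent
This paper deals with the controlled heat equation
\begin{equation}\label{heat}
\begin{cases}
\rho\big(x,\frac x\e\big)\dfrac{\partial u_\e}{\partial t}
-\dv\Big(A\big(x,\frac x\e\big)\nabla u_\e\Big)=1_\omega v_\e
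&\text{in }\Omega\times(0,T),\\
u_\e=0&\text{on }\partial\Omega\times(0,T),\\
u_\e(0)=u^0&\text{in }\Omega .
\end{cases}
\end{equation}
Here $\Omega\subset\R^N$ is a smooth, bounded, connected open set and $\omega$
is any nonempty open subset of $\Omega$. The density $\rho(x,y)$ and the
conductivity $A(x,y)$ are periodic in $y$. A null control is a function $v_\e$
for which $u_\e(T)=0$. The question is whether null controls can be chosen
bounded in $L^2$ as $\e\to0$.

For fixed $\e$ and smooth coefficients, null controls exist by the theorems of
Lebeau--Robbiano \cite{LR} and Fursikov--Imanuvilov \cite{FI}, but the resulting
bounds blow up as $\e\to0$. Approximate controls stay bounded \cite{Z1}. For
$N=1$, L\'opez and Zuazua \cite{LZ} obtained bounded null controls, and
Alessandrini and Escauriaza \cite{AE} later removed all regularity and
periodicity assumptions. The case $N\ge2$ was left open in \cite{LZ} (see also
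the survey \cite{Z2}), and we know of no solution. The closest results concern
waves and require geometric conditions on the control region. Lebeau \cite{Le}
reaches frequencies of order $\e^{-1}$ when only the density oscillates. Lin and
Shen \cite{LS} reach frequencies of order $\e^{-1/3}$ for a periodic
conductivity. For periodic elliptic equations, interior three-ball inequalities
with a remainder are due to Kenig and Zhu \cite{KZ} and, with an exponentially
small remainder, to Armstrong, Kuusi and Smart \cite{AKS}.

Our locally periodic setting follows, and our method resembles, the work of
Allaire and Palombaro \cite{AP} on the
Schr\"odinger equation. They look at a window of size $\sqrt\e$ around a point.
In that window the solution factors into one Bloch wave and an envelope. The slow
modulation of the medium survives only through a quadratic term, which confines
the envelope when it is positive. We use a Carleman weight $e^\Phi$ to supply the
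modulation. Conjugation by $e^\Phi$ shifts the Bloch frequency by
$i\e\nabla\Phi(x)$, so even a periodic operator becomes locally periodic. If
$|\nabla\Phi|$ is of order $\tau$, the window has size $\tau^{-1/2}$, which is
$\sqrt\e$ at the top of our range. In each window we factor out a Bloch wave, and
the Hessian of $\Phi$ provides a Gaussian confinement. The outcome is a Carleman
estimate for $\tau\lesssim1/\e$, with no remainder and no regularity in $y$
(Proposition \ref{carleman}). The windows may shrink near $\partial\Omega$, which
lets us reach the boundary without analysing boundary layers.

We now describe the results. Theorem \ref{spectral} states that every sum $f$ of
Dirichlet eigenfunctions with eigenvalues at most $k^2$ satisfies
\[
\|f\|_{L^2(\Omega)}\le e^{Ck}\|f\|_{L^2(\omega)}
\qquad\text{for }1\le k\le\delta/\e ,
\]
with $C$ and $\delta$ independent of $\e$. Theorem \ref{control} then gives
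bounded controls that bring the state to size $e^{-cT/\e^2}$. In this generality
both statements are optimal (Remark \ref{sharp}). Theorem \ref{control} also
gives bounded \emph{exact} null controls, for every $T$ and $\omega$, in two
cases: isotropic $C^1$ conductivities in any dimension, and all smooth periodic
conductivities in the plane. We do not decide exact uniform controllability for
smooth anisotropic conductivities outside these two cases.

Several ingredients are borrowed. The expansion of the cell problem is that
of Bloch wave homogenization \cite{CV}. Division on a small circle is Malgrange's
device, and localization at scale $\tau^{-1/2}$ is classical for smooth
coefficients (see \cite{Ho} for both). The elliptic extension of $f$ comes from
\cite{LR,JL}, and the telescoping argument from \cite{Mi}. The separate treatment
of frequencies below and above $1/\e$ follows \cite{LZ}. Above $1/\e$ we combine
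the exponent $2/3$ for elliptic systems \cite{DZZ} with analyticity in time, in
the spirit of \cite{LO}.

\section{Preliminaries}

\noindent
This section contains the hypotheses, the notation, and the estimates for a
purely periodic operator on which Section \ref{main} rests.

\step{Hypothesis H1.}
The real symmetric matrix $A(x,y)$ and the scalar $\rho(x,y)$ are defined on
$\R^N\times\T^N$, where $\T^N=\R^N/\mathbb Z^N$. They are measurable in $y$, and
Lipschitz in $x$ uniformly in $y$. For some $\mu\in(0,1]$ we have
$\mu\le A\le\mu^{-1}$ and $\mu\le\rho\le\mu^{-1}$.

\step{Hypothesis H2.}
One of the following holds:
\begin{itemize}
\item[(i)] $A=a(x,y)\,\mathrm{Id}$ with $a$ of class $C^1$;
\item[(ii)] $N=2$ and $A=A(y)$ is of class $C^\infty$.
\end{itemize}

\step{Notation.}
We write $\rho^\e(x)=\rho(x,x/\e)$, and similarly for other functions. The
operator $H=-(\rho^\e)^{-1}\dv(A^\e\nabla\,\cdot)$ with Dirichlet conditions is
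self-adjoint and positive in $L^2(\Omega,\rho^\e dx)$. The norm of this space is
$\|\cdot\|$, and $\|\cdot\|_E$ is the same norm on a subset $E$. The usual $L^2$
norm is $\|\cdot\|_2$. We denote by $E_k$ the span of the eigenfunctions of $H$
with eigenvalue at most $k^2$, and we put
$d(x)=\operatorname{dist}(x,\partial\Omega)$. Constants $C$ and $c$ may change
from line to line but never depend on $\e\in(0,1]$ or on $k$. All functions are
real, except in the next two lemmas.

\medskip
We shall work in dimension $D=N$ or $D=N+1$. Let $\cA(y)$ be a real symmetric
measurable matrix on $\T^D$ with $\mu\le\cA\le\mu^{-1}$. Its homogenized matrix
$\cA^{\rm h}$ satisfies the same bounds. For a complex Bloch frequency
$\zeta\in\C^D$ consider the bilinear form
\[
b_\zeta(U,W)=\int_{\T^D}\cA(\nabla+i\zeta)U\cdot(\nabla-i\zeta)W\,dy
=b_{-\zeta}(W,U).
\]
In the next two lemmas, constants depend only on $D$ and $\mu$.

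\begin{lemma}\label{cell}
For $|\zeta|$ small, $\operatorname{Re}b_\zeta(W,\overline W)\ge c\|W\|_{H^1}^2$
for all $W$ of mean zero. There are a unique $\psi(\zeta)\in H^1(\T^D)$ of mean
one and a unique $\Lambda(\zeta)\in\C$ such that
\begin{equation}\label{celleq}
b_\zeta(\psi(\zeta),W)=\Lambda(\zeta)\int_{\T^D}W\,dy
\qquad\text{for all }W\in H^1(\T^D).
\end{equation}
Both are holomorphic in $\zeta$, the function $\Lambda$ is even, and
\begin{equation}\label{expansion}
\|\psi(\zeta)-1\|_{H^1}\le C|\zeta|,\qquad
|\Lambda(\zeta)-\cA^{\rm h}\zeta\cdot\zeta|\le C|\zeta|^3 .
\end{equation}
\end{lemma}

\begin{proof}
Coercivity follows from the Poincar\'e inequality. By the Lax--Milgram lemma,
the test functions of mean zero determine $\psi(\zeta)-1$, which is holomorphic
in $\zeta$. The choice $W=1$ then determines $\Lambda$. The choice
$W=\psi(-\zeta)$ and the symmetry of $b$ give $\Lambda(\zeta)=\Lambda(-\zeta)$.

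Let $\chi_j$ be the usual correctors of mean zero, defined by
$\dv\cA(\nabla\chi_j+e_j)=0$. Coercivity gives
$\psi=1+i\sum_j\zeta_j\chi_j+O(|\zeta|^2)$ in $H^1$. Inserting this in
$\Lambda=b_\zeta(\psi,1)$ yields \eqref{expansion}.
\end{proof}

The function $\Lambda$ plays the role of the first Bloch eigenvalue. It can
vanish at complex frequencies. The next lemma divides by it, at the price of a
slightly larger weight.

\begin{lemma}\label{frozen}
There is $\delta_1>0$ with the following property. Let $\eta\in\R^D$ and
$\sigma=|\eta|$, let $\nu$ be a unit vector, and assume that
\[
|\eta-\sigma\nu|\le\mu^2\sigma/2,\qquad 0<h\le\delta_1\sigma,\qquad
\e\sigma\le\delta_1 .
\]
If $u\in H^1(\R^D)$ and $g,G\in L^2(\R^D)$ have compact support and
$-\dv(\cA(X/\e)\nabla u)=g+\dv G$, then
\begin{equation}\label{frozenest}
\sigma h\,\|e^{\eta\cdot X}u\|_2\le
C\,\big\|e^{\eta\cdot X+h|\nu\cdot X|}(|g|+\sigma|G|)\big\|_2 .
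\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $\e=1$. The Floquet transform (see \cite{Ku})
\[
\hat u(\zeta)(y)=\sum_{j\in\mathbb Z^D}u(y+j)e^{-i\zeta\cdot(y+j)}
\]
is entire in $\zeta$. If $Q$ is any translate of $[-\pi,\pi]^D$, then
\begin{equation}\label{parseval}
\int_Q\|\hat u(\xi+i\eta)\|_2^2\,d\xi=(2\pi)^D\|e^{\eta\cdot y}u\|_2^2 ,
\end{equation}
and likewise for $g$ and $G$, with any $\eta$. The equation becomes
\begin{equation}\label{fibre}
b_\zeta(\hat u,W)=\int_{\T^D}\big(\hat gW-\hat G\cdot(\nabla-i\zeta)W\big)dy .
\end{equation}
Put $F(\zeta)=\|\hat g(\zeta)\|_2+\sigma\|\hat G(\zeta)\|_2$. We claim that for
$\zeta=\xi+i\eta$ with $\xi\in[-\pi,\pi]^D$,
\begin{equation}\label{claim}
(\sigma h)^2\|\hat u(\zeta)\|_2^2\le
CF(\zeta)^2+C\int_0^{2\pi}F(\zeta+he^{i\vartheta}\nu)^2\,d\vartheta .
\end{equation}
Integrating this in $\xi$ and using \eqref{parseval} gives \eqref{frozenest}.

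Suppose first that $|\xi|\ge2\sigma/\mu$. Let $V=(\nabla+i\xi)\hat u$. By Fourier
series $\|V\|_2\ge|\xi|\,\|\hat u\|_2$. Hence
\[
\operatorname{Re}b_\zeta(\hat u,\overline{\hat u})
=\int_{\T^D}\big(\cA V\cdot\overline V-\cA\eta\cdot\eta\,|\hat u|^2\big)dy
\ge\frac\mu2\|V\|_2^2 .
\]
Then \eqref{fibre} gives $\sigma^2\|\hat u\|_2\le\sigma\|V\|_2\le CF(\zeta)$,
which implies \eqref{claim}.

Suppose now that $|\xi|<2\sigma/\mu$, so that Lemma \ref{cell} applies. Let
$m(\zeta)$ be the mean of $\hat u(\zeta)$, an entire function. The difference
$\hat u-m\psi(\zeta)$ has mean zero, so coercivity gives
\begin{equation}\label{factor}
\|\hat u-m\psi(\zeta)\|_2\le C(\|\hat g\|_2+\|\hat G\|_2)\le CF(\zeta)/\sigma .
\end{equation}
Testing \eqref{fibre} at a frequency $\zeta'$ with $W=\psi(-\zeta')$ and using
\eqref{expansion}, we find
\begin{equation}\label{divide}
|\Lambda(\zeta')m(\zeta')|\le CF(\zeta')\qquad\text{for }|\zeta'-\zeta|\le h .
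\end{equation}
Let $p(z)=\Lambda(\zeta+z\nu)$. We have $\cA^{\rm h}\eta\cdot\nu\ge\mu\sigma/2$.
For small $\delta_1$, \eqref{expansion} and Cauchy's estimates therefore give
$|p'(0)|\ge\mu\sigma/2$ and
\[
|p(z)-p(0)-p'(0)z|\le Ch^2\le|p'(0)|h/4\qquad\text{for }|z|\le h .
\]
If $|p(0)|\ge|p'(0)|h/2$, we use \eqref{divide} at $\zeta'=\zeta$. Otherwise
$|p|\ge|p'(0)|h/4$ on the circle $|z|=h$, and we use \eqref{divide} on this
circle together with the mean value property of $m$. In both cases
$(\sigma h)^2|m(\zeta)|^2$ is bounded by the right-hand side of \eqref{claim}.
With \eqref{factor}, this proves \eqref{claim}.
\end{proof}

We shall also use the classical global Carleman estimate (see \cite{FI} and
\cite[Chapter 3]{LLR}).

\begin{proposition}\label{classical}
Let $A_0$ be a constant positive definite matrix and $\omega'\subset\Omega$ a
nonempty open set. There are $\varphi\in C^2(\overline\Omega)$, with
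$cd\le\varphi\le Cd$, and $\tau_0$ such that
\[
\tau^3\|e^{\tau\varphi}w\|_2^2+\tau\|e^{\tau\varphi}\nabla w\|_2^2\le
C\|e^{\tau\varphi}\dv(A_0\nabla w)\|_2^2
+C\tau^3\|e^{\tau\varphi}w\|_{L^2(\omega')}^2
\]
for all $\tau\ge\tau_0$ and all $w\in H^2(\Omega)\cap H^1_0(\Omega)$.
\end{proposition}

\section{Main results}\label{main}

\noindent
We start with an a priori estimate, which says that a sum of eigenfunctions
cannot concentrate very close to the boundary.

\begin{lemma}\label{apriori}
There is $c_0\in(0,1)$ such that, for $k\ge1$, $f\in E_k$ and $l\le c_0/k$,
\[
\|\nabla f\|\le Ck\|f\|,\qquad \|f\|_{\{d\le3l\}}\le\tfrac12\|f\| .
\]
\end{lemma}

\begin{proof}
The first bound follows from the spectral theorem and ellipticity. The second
follows from the first and Hardy's inequality $\|f/d\|\le C\|\nabla f\|$.
\end{proof}

\begin{theorem}\label{spectral}
Under {\bf H1} there are $\delta\in(0,1]$ and $C$ such that
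\[
\|f\|\le e^{Ck}\|f\|_\omega
\qquad\text{for all }1\le k\le\delta/\e\text{ and }f\in E_k .
\]
\end{theorem}

\begin{theorem}\label{control}
Under {\bf H1} there is $\e_0>0$ such that the following holds for
$0<\e\le\e_0$, $0<T\le1$ and $u^0\in L^2(\Omega)$.
\begin{itemize}
\item[(a)] There is a control for \eqref{heat} such that
\[
\|v_\e\|_{L^2(\omega\times(0,T))}\le e^{C/T}\|u^0\|,\qquad
\|u_\e(T)\|\le e^{C/T}e^{-\delta^2T/(2\e^2)}\|u^0\| .
\]
\item[(b)] If {\bf H2} also holds, there is a control such that
\[
\|v_\e\|_{L^2(\omega\times(0,T))}\le C_T\|u^0\|,\qquad u_\e(T)=0,
\]
where $C_T$ is independent of $\e$ and $u^0$.
\end{itemize}
\end{theorem}

For $T>1$ one simply switches the control off at time $1$.

\begin{remark}\label{sharp}
Suppose that $\Omega\setminus\overline\omega\neq\emptyset$. The growth $e^{Ck}$
is optimal already for the Laplacian \cite{JL}.

For $N\ge3$, Filonov \cite{Fi} constructed a H\"older continuous, uniformly
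elliptic matrix whose divergence form operator has a compactly supported
eigenfunction. Shrink the support into a period cell, modify the matrix away from
the support, and extend it periodically. With $\rho=1$ and $\e$ small, $H$ then
has an eigenfunction which vanishes on $\omega$ and whose eigenvalue is
$\lambda_*\e^{-2}$, with $\lambda_*$ fixed. No control acts on this mode. So under
{\bf H1} alone, the range $k\lesssim1/\e$ and the remainder $e^{-cT/\e^2}$ are
optimal up to the constants, and (b) is false.
\end{remark}

The proofs rely on two propositions. The first is the Carleman estimate. Let
$\cA(X,y)$ satisfy on $\R^D\times\T^D$ the assumptions made on $A$ in {\bf H1},
and put $\cL=-\dv(\cA(X,X/\e)\nabla\,\cdot)$. In the statement, $r$ is the size
of the window and $1/h$ is the width of the Gaussian confinement in the direction
$\nu$.

\begin{proposition}\label{carleman}
For every $C_0\ge1$ there are $\beta_0\ge1$, $\delta_0>0$ and $C$, depending only
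on $C_0$, $D$, $\mu$ and the Lipschitz constant of $\cA$, with the following
property. On an open set $O\subset\R^D$, let $\Phi$ be a $C^2$ function, $\nu$ a
$C_0$-Lipschitz field of unit vectors, and $r$ a positive
$\frac1{10}$-Lipschitz function. Let $\beta\ge\beta_0$, put
$\sigma=|\nabla\Phi|$ and $h=\beta/r$, and assume that
\begin{equation}\label{weights}
\begin{gathered}
|\nabla\Phi-\sigma\nu|\le\mu^2\sigma/2,\qquad
|\nabla^2\Phi-h^2\nu\otimes\nu|\le C_0r^{-2},\\
\beta^2\le\delta_0\sigma r,\qquad \sigma r^2\le C_0,\qquad \e\sigma\le\delta_0 .
\end{gathered}
\end{equation}
Let $K$ be a compact set such that $B(X,2r(X))\subset O$ for all $X\in K$. If
$u\in H^1$ and $g,G\in L^2$ are supported in $K$ and $\cL u=g+\dv G$, then
\begin{equation}\label{carl}
\big\|he^\Phi(\sigma|u|+|\nabla u|)\big\|_2\le
C\big\|e^\Phi(|g|+\sigma|G|)\big\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
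No constant in this proof depends on $\beta$. For small $\delta_0$,
\eqref{weights} implies
\[
1/r\le h\le\delta_0\sigma,\qquad hr^2\le1,\qquad r\le1 .
\]
Let $S$ be the union of the balls $B(X,r(X)/4)$ over $X\in K$. Fix $X_*\in S$,
denote values at $X_*$ by a subscript $*$, and let $B_*=B(X_*,r_*)\subset O$. On
$B_*$ the functions $r$ and $h$ stay within a factor $10/9$ of $r_*$ and $h_*$.
Since $|\nabla\sigma|\le(\beta^2+C_0)r^{-2}$, the function $\sigma$ stays within
a factor $2$ of $\sigma_*$ if $\delta_0$ is small. Set
\[
z=h_*\nu_*\cdot(X-X_*),\qquad \ell(X)=\Phi_*+\nabla\Phi_*\cdot(X-X_*).
\]
On $B_*$ we have $h_*|\nu-\nu_*|r_*\le C_0$. Taylor's formula and
\eqref{weights} therefore give the Gaussian bounds
\begin{equation}\label{gauss}
\tfrac14z^2-C\le\Phi-\ell\le z^2+C\qquad\text{on }B_* .
\end{equation}

We now freeze the slow variable. Let $\theta$ be a cut-off supported in $B_*$,
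equal to $1$ on $B(X_*,r_*/2)$, with $|\nabla\theta|\le C/r_*$. Write
$\cA^\e=\cA(X,X/\e)$ and $\cA^\e_*=\cA(X_*,X/\e)$. Then
$-\dv(\cA^\e_*\nabla(\theta u))=\tilde g+\dv\tilde G$ with
\[
\tilde g=\theta g-(G+\cA^\e\nabla u)\cdot\nabla\theta,\qquad
\tilde G=\theta G-u\cA^\e\nabla\theta+(\cA^\e-\cA_*^\e)\nabla(\theta u).
\]
Since $|\cA^\e-\cA^\e_*|\le Cr_*$ on $B_*$ and $\sigma r\le C_0/r$, we have
\[
|\tilde g|+\sigma_*|\tilde G|\le CF\,1_{B_*},\qquad
F:=|g|+\sigma|G|+r^{-1}(\sigma|u|+|\nabla u|).
\]
Apply Lemma \ref{frozen} with origin $X_*$ and parameters $\nabla\Phi_*$,
$\nu_*$, $h_*$. By \eqref{gauss}, $\ell\ge\Phi-z^2-C$ and
$\ell+|z|\le\Phi-|z|+C$. Hence
\begin{equation}\label{window}
\int_{B(X_*,r_*/2)}e^{-2z^2}\,\sigma^2h^2e^{2\Phi}u^2\,dX\le
C\int_{B_*}e^{-2|z|}\,e^{2\Phi}F^2\,dX .
\end{equation}

Integrate \eqref{window} over $X_*\in S$ against $h_*r_*^{1-D}dX_*$, and exchange
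the order of integration. Fix $X\in K$. For $X\in B_*$, the quantity $z$ differs
by $O(1)$ from $h_*\nu(X)\cdot(X-X_*)$. The centres satisfying
\[
|X-X_*|<r(X)/4,\qquad |\nu(X)\cdot(X-X_*)|<1/(4h(X))
\]
fill a set of measure at least $c\,r(X)^{D-1}/h(X)$. So the integral in $X_*$ on
the left is at least $c$. The integral in $X_*$ on the right is at most $C$, by
integrating first in the direction $\nu(X)$. We obtain
\begin{equation}\label{summed}
\|\sigma he^\Phi u\|_2\le C\|e^\Phi F\|_2 .
\end{equation}

Finally, test the equation with $h^2e^{2\Phi}u$. Since
$|\nabla(he^\Phi)|\le2\sigma he^\Phi$ and $h\le\sigma$, this gives
\[
\|he^\Phi\nabla u\|_2\le C\|\sigma he^\Phi u\|_2+C\|e^\Phi(|g|+\sigma|G|)\|_2 .
\]
Together with \eqref{summed}, this bounds the left-hand side of \eqref{carl} by
$C\|e^\Phi F\|_2$. Since $r^{-1}=h/\beta$, the last term of $F$ is absorbed when
$\beta_0$ is large.
\end{proof}

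The following special case will be used twice. Let $q\in C^2(O)$ be bounded and
$1$-Lipschitz, with $|\nabla q|=1$ and $\nabla q$ Lipschitz. Take
\[
\beta=\beta_0,\qquad \Phi=\tau e^{\beta^2q},\qquad \nu=\nabla q,\qquad
r=\sigma^{-1/2}.
\]
Then $\sigma=\beta^2\Phi$ and
$\nabla^2\Phi=\beta^2\sigma\,\nu\otimes\nu+\sigma\nabla^2q$. So the hypotheses
hold for $\tau_0\le\tau\le c/\e$, provided $K$ stays at a fixed positive distance
from $\partial O$, and
\begin{equation}\label{simple}
\tau^{3/2}\|e^\Phi u\|_2+\tau^{1/2}\|e^\Phi\nabla u\|_2\le
C\|e^\Phi(|g|+\tau|G|)\|_2 .
\end{equation}
If $\cA$ does not depend on $y$, then $\e$ is arbitrary and there is no upper
bound on $\tau$.

The second proposition concerns frequencies above $1/\e$. Its cost is larger than
$e^{Ck}$, but still small compared with the dissipation $e^{-k^2t}$.

\begin{proposition}\label{high}
Assume {\bf H1} and {\bf H2}, and fix $\delta\in(0,1]$. There are $\e_0>0$, $C$
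and, for each $\alpha\in(0,1)$, a constant $C_\alpha\ge1$ with the following
property. If $\e\le\e_0$, $k\ge\max(1,\delta/\e)$ and
$m=\lceil C\alpha^2\e^{-2}+C_\alpha k^{4/3}\rceil$, then
\begin{equation}\label{sample}
\|f\|\le e^{m}\sum_{i=0}^m\big\|e^{-iH/(4k^2)}f\big\|_\omega
\qquad\text{for all }f\in E_k .
\end{equation}
Here $i$ is an integer index.
\end{proposition}

\begin{proof}
Let $P=1-e^{-H/(4k^2)}$, so that $0\le P\le\frac14$ on $E_k$. Set $f_n=(2P)^nf$
and $\bff=(f_n)_{n\ge0}$. We regard $\bff$ as an $\ell^2$-valued function and
write $|\bff|$ for its pointwise norm. We have $\|f_n\|\le2^{-n}\|f\|$. From
$H=4k^2\sum_{j\ge1}P^j/j$ we get
\[
Hf_n=4k^2\sum_{j\ge1}\frac{2^{-j}}{j}f_{n+j},\qquad\text{hence}\qquad
|H\bff|\le4k^2|\bff|\quad\text{pointwise.}
\]
We claim that
\begin{equation}\label{vector}
\|\bff\|\le e^{C\tau}\|\bff\|_\omega
\qquad\text{with }\tau=C\alpha^2\e^{-2}+C_\alpha k^{4/3}.
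\end{equation}
Assume this for the moment. The indices $n>n_0$ contribute at most
$e^{C\tau}2^{-n_0}\|f\|$ to the right-hand side. This is at most $\|f\|/2$ for
$n_0=\lceil C'\tau\rceil$ with $C'$ large. For $n\le n_0$ the binomial formula
gives
\[
\|f_n\|_\omega\le4^n\sum_{i\le n_0}\|e^{-iH/(4k^2)}f\|_\omega .
\]
So \eqref{sample} follows after enlarging $C$ and $C_\alpha$. It remains to prove
\eqref{vector}. Scalar Carleman estimates will be applied to each component, and
their squares summed.

\step{Case (i).}
Choose a smooth function $b(x,y)$ within $\alpha$ of $\frac12\log a$ in
$C^1(\overline\Omega\times\T^N)$, and let $\bw=e^{b^\e}\bff$. Then
\begin{align*}
\Delta\bw={}&-\frac{\rho^\e}{a^\e}e^{b^\e}H\bff
+(2\nabla b^\e-\nabla\log a^\e)\cdot(\nabla\bw-\bw\nabla b^\e)\\
&+(\Delta b^\e+|\nabla b^\e|^2)\bw .
\end{align*}
Since $\e^{-1}\le k/\delta$, this gives
\[
|\Delta\bw|\le C_\alpha k^2|\bw|+C\alpha\e^{-1}|\nabla\bw| .
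\]
In Proposition \ref{classical}, with $A_0=\mathrm{Id}$ and $\omega'=\omega$, both
terms are absorbed for $\tau$ as in \eqref{vector}. The claim follows.

\step{Case (ii).}
Put $\kappa=\max(1,k\e)$. We first show that for each fixed $L\ge4$, and $\e$
small,
\begin{equation}\label{collar}
\|\bff\|\le e^{C\kappa^{4/3}}\|\bff\|_{H^1(\{d>L\e\})},
\end{equation}
where $C$ depends on $L$. Work in the variable $y=x/\e$, in which
$|\dv(A\nabla\bff)|\le C\kappa^2|\bff|$ and
$\|\nabla\bff\|_2\le C\kappa\|\bff\|_2$. Let $q$ be the signed distance to the
boundary of $\Omega/\e$, positive inside, and let $O=\{-1<q<L+2\}$. Estimate
\eqref{simple} holds for the operator $-\dv(A(y)\nabla\,\cdot)$, which now has no
fast variable, with constants independent of $\e$.

Let $l=c_0/\kappa$. Apply \eqref{simple} to $\theta(q)\bff$, where $\theta=1$ on
$[2l,L]$ and $\theta$ is supported in $[l,L+1]$. Take $\tau=M\kappa^{4/3}$ with
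$M$ large. The term $\kappa^2\theta|\bff|$ is absorbed, and $\Phi$ increases by
at least $\tau l$ between $q=2l$ and $q=3l$. Hence
\[
\|\bff\|_{L^2(3l<q<L)}\le C\tau^{-1/2}l^{-1}e^{-\tau l}\|\bff\|_2
+e^{C\tau}\|\bff\|_{H^1(q>L)} .
\]
Since $\tau l=Mc_0\kappa^{1/3}$, the first coefficient is as small as we wish,
uniformly in $\kappa\ge1$, when $M$ is large. Lemma \ref{apriori} now gives
\eqref{collar}.

Next we use periodic isothermal coordinates (uniformization of the torus; see
also \cite[Section 6]{FK}). There is a smooth diffeomorphism $Y(y)=y+\chi(y)$ of
$\R^2$, with $\chi$ periodic, such that
\[
\frac{DY\,A\,DY^T}{|\det DY|}=\tilde a(Y)A_0 ,
\]
where $\tilde a>0$ is smooth and periodic and $A_0$ is a constant positive
definite matrix. Let $L_0=1+\sup|\chi|$. In the variable $Z=\e Y(x/\e)$, which
satisfies $|Z-x|\le L_0\e$, the function $\bw=\tilde a(Z/\e)^{1/2}\bff$ is
defined on $\{Z\in\Omega:d(Z)>L_0\e\}$. There
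\[
|\dv(A_0\nabla\bw)|\le Ck^2|\bw|,\qquad \|\bw\|_{H^1}\le Ck\|\bff\| .
\]

Fix $\omega'\Subset\omega$ and take $\varphi$ from Proposition \ref{classical}.
Fix $L$ so large that the values of $\varphi$ on $\{d>(L-L_0)\e\}$ exceed its
values on $\{d\le3L_0\e\}$ by at least $\e$. Cut $\bw$ off in the layer
$2L_0\e\le d\le3L_0\e$. The commutator has $L^2$ norm at most $Ck^2\|\bff\|$.
Proposition \ref{classical} with $\tau=M'k^{4/3}$ and $M'$ large gives, back in
the variable $x$,
\[
\|\bff\|_{H^1(\{d>L\e\})}\le Ck^3e^{-\tau\e}\|\bff\|+e^{C\tau}\|\bff\|_\omega .
\]
Insert this in \eqref{collar}. We have $\tau\e\ge M'\delta k^{1/3}\kappa$ and
$\kappa\le k$. So $Ck^3e^{C\kappa^{4/3}-\tau\e}\le\frac12$ for $M'$ large, which
proves \eqref{vector}.
\end{proof}

\medskip\noindent
{\bf Proof of Theorem \ref{spectral}.}
Let $f=\sum_jc_j\phi_j$ with $\|f\|=1$, where the $\phi_j$ are orthonormal,
$H\phi_j=k_j^2\phi_j$ and $0<k_j\le k$. Define
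\[
U(x,s)=\sum_jc_j\frac{\sinh(k_js)}{k_j}\phi_j(x)\quad\text{for }s\ge0,
\qquad U(x,s)=0\quad\text{for }s\le0 .
\]
Take $D=N+1$, $X=(x,s)$ and $\cA=\operatorname{diag}(A,\rho)$. Then
\begin{equation}\label{ext}
\cL U=-\partial_s(\rho^\e f\,1_{s>0})\quad\text{in }\Omega\times\R,\qquad
\|U\|_{H^1(\Omega\times(-\infty,4))}\le Ce^{4k}.
\end{equation}
In particular $\cL U=0$ for $s>0$. Moreover, for $s\ge1$,
\begin{equation}\label{slices}
U(\cdot,s)\in E_k,\qquad \|U(\cdot,s)\|\ge1,\qquad
\|\nabla_{x,s}U(\cdot,s)\|\le Ck\|U(\cdot,s)\| .
\end{equation}

\step{First step.}
Call a set $E\subset\Omega\times(-\infty,4)$ \emph{visible} if for every $M$
there are $C_M$ and $\delta_M>0$ such that
\[
\|U\|_{H^1(E)}\le e^{C_Mk}\|f\|_\omega+e^{-Mk}
\]
for all $\e$, all $1\le k\le\delta_M/\e$ and all $f$ as above. Subsets and finite
unions of visible sets are visible. We show that every compact subset of
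$\Omega\times(0,4)$ is visible.

Suppose that the closure of $B(X_0,4R)$ lies in $\omega\times(-\infty,4)$ or in
$\Omega\times(0,4)$. Let $\theta$ be a cut-off equal to $1$ for
$R\le|X-X_0|\le3R$ and supported in $R/2\le|X-X_0|\le4R$. Apply \eqref{simple} to
$\theta U$ with $q=-|X-X_0|$. The source in \eqref{ext} is bounded in terms of
$\|f\|_\omega$ in the first case and is absent in the second. As $\Phi$ decreases
with $|X-X_0|$, we get for $\tau_0\le\tau\le c/\e$
\[
\|U\|_{H^1(B(X_0,2R))}\le
e^{C\tau}\big(\|U\|_{H^1(B(X_0,R))}+\|f\|_\omega\big)+Ce^{4k-c\tau}.
\]
Taking for $\tau$ a large multiple of $k$, we see that $B(X_0,2R)$ is visible if
$B(X_0,R)$ is.

Start with $X_0=(x_0,-R)$, where $x_0\in\omega$ and $R$ is small. Then $U=0$ on
$B(X_0,R)$, so some ball in $\Omega\times(0,4)$ is visible. By repeated doubling,
if a point of $\Omega\times(0,4)$ has a visible neighbourhood, then the ball
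around it of radius one quarter of its distance to the boundary is visible. The
set of such points is thus nonempty, open and closed in $\Omega\times(0,4)$.
Connectedness and compactness give the assertion.

\step{Second step.}
We build a weight adapted to the boundary. Choose $d_1>0$ such that $d$ is smooth
on $\{x\in\overline\Omega:d\le d_1\}$. Choose $C_0$ large in terms of $\Omega$,
let $\beta=\beta_0$, and decrease $d_1$ so that $d_1\le\beta^{-2}$. Put
\[
\gamma=\frac{\mu^2}{24},\qquad d_0=\min\Big(\frac{d_1}4,\frac\gamma{32}\Big),
\qquad l=\frac{\min(c_0,d_0/4)}{k},\qquad \tau=Mk .
\]
The constant $M$ will be large. Both $\tau$ and $\tau l$ then tend to infinity
with $M$, uniformly in $k\ge1$. On
$O=\{x\in\Omega:l/4<d<d_1\}\times(\frac12,\frac72)$ define
\[
\Phi=\Gamma(d)-\gamma\tau(s-2)^2,\qquad
\Gamma(d)=\tau d+\tfrac12\beta^2\tau d^2-100\beta^2\log d,
\]
\[
\nu=(\nabla d,0),\qquad r=(\tau+100d^{-2})^{-1/2}.
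\]

We check the hypotheses of Proposition \ref{carleman}. The function $r$ is
$\frac1{10}$-Lipschitz, with $r\le d/10$ and $r\le\tau^{-1/2}$. If
$\tau l\ge800\beta^2$, then
\[
\tau/2\le\Gamma'\le2\tau,\qquad \Gamma''=\beta^2r^{-2}=h^2 .
\]
Also $|\partial_s\Phi|\le3\gamma\tau$. Hence $\tau/2\le\sigma\le3\tau$ and
$|\nabla\Phi/\sigma-\nu|\le12\gamma=\mu^2/2$. The remaining part of the Hessian,
$\Gamma'\nabla^2d$ together with $\partial_s^2\Phi$, is at most
$C_0\tau\le C_0r^{-2}$. Finally $\sigma r^2\le3$ and
$\sigma r\ge c\min(\tau^{1/2},\tau l)$. So \eqref{weights} holds for $M$ large
and $3Mk\e\le\delta_0$. Note that $\sigma h\ge\tau/d$.

\step{Third step.}
Let $\theta=\theta_1(d)\theta_2(s)$. Here $\theta_1=1$ on $[2l,d_0]$ and
$\theta_1$ is supported in $[l,2d_0]$, while $\theta_2=1$ on
$[\frac32,\frac52]$ and $\theta_2$ is supported in $[1,3]$. The support of
$\theta$ is an admissible set $K$ in Proposition \ref{carleman}. Since
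$\cL U=0$ there, \eqref{carl} gives
\begin{equation}\label{bdry}
\Big\|\frac\tau d\,e^\Phi\theta U\Big\|_2\le
C\big\|e^\Phi|\nabla\theta|(|\nabla U|+\tau|U|)\big\|_2 .
\end{equation}
Set $K_0=\{x\in\Omega:d\ge d_0\}\times[1,3]$, $w(s)=\theta_2(s)e^{-\gamma\tau(s-2)^2}$, and
\[
I^2=\int w^2\,\|U(\cdot,s)\|^2\,ds,\qquad
J^2=\int w^2\,\|U(\cdot,s)\|_{\{3l<d<d_0\}}^2\,ds .
\]

The function $\Gamma(d)-\log d$ is increasing for $l\le d<d_1$. So the left-hand
side of \eqref{bdry} is at least $c\,\tau l^{-1}e^{\Gamma(3l)}J$. The right-hand
side has three parts: the layer $l\le d\le2l$, the layer $d_0\le d\le2d_0$, and
the region $|s-2|\ge\frac12$. By \eqref{slices} and \eqref{ext} they are bounded,
respectively, by
\[
C\tau l^{-1}e^{\Gamma(2l)}I,\qquad
C\tau e^{\Gamma(2d_0)}\|U\|_{H^1(K_0)},\qquad
C\tau e^{\Gamma(2d_0)-\gamma\tau/4+4k}.
\]
We have $\Gamma(3l)-\Gamma(2l)\ge\tau l/2$ and
$\Gamma(2d_0)-\Gamma(3l)\le4\tau d_0\le\gamma\tau/8$. Therefore
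\[
J\le Ce^{-\tau l/2}I+Ce^{\gamma\tau/8}\|U\|_{H^1(K_0)}+Ce^{4k-\gamma\tau/8},
\]
with $C$ independent of $M$.

On the other hand, Lemma \ref{apriori}, applied for each $s$, gives
\[
I\le\tfrac12I+J+C\|U\|_{L^2(K_0)} ,
\]
and \eqref{slices} gives $I\ge c\tau^{-1/4}$. We now fix $M$ so large that both
$Ce^{-\tau l/2}I$ and $Ce^{4k-\gamma\tau/8}$ are at most $I/8$ for all $k\ge1$.
It follows that $\|U\|_{H^1(K_0)}\ge e^{-C_1k}$ for some $C_1$. By the first step
$K_0$ is visible, so that
\[
e^{-C_1k}\le e^{Ck}\|f\|_\omega+e^{-(C_1+1)k}
\]
for $1\le k\le\delta/\e$, if $\delta$ is small. This proves the theorem.
\qed

\bigskip\noindent
{\bf Proof of Theorem \ref{control}.}
Take $\delta$ from Theorem \ref{spectral}, and $\e_0\le\delta$. Under {\bf H2},
take $\e_0$ also small enough for Proposition \ref{high}.

\step{First step.}
Let $\mathcal X$ be either $L^2(\Omega)$ or $E_{\delta/\e}$. Let $K_j=2^jK_0$ for
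$j\ge0$, where now $K_0\ge1$ is a number. Suppose that there are integers
$m_j\ge K_j$ such that \eqref{sample} holds with $(k,m)=(K_j,m_j)$ for all
$f\in\mathcal X\cap E_{K_j}$, and that
\begin{equation}\label{budget}
30\sum_{j\ge0}m_jK_j^{-2}\le T .
\end{equation}
We claim that
\begin{equation}\label{obs}
\|e^{-TH}z\|\le e^{3m_0}\int_0^T\|e^{-tH}z\|_\omega\,dt
\qquad\text{for all }z\in\mathcal X .
\end{equation}

Put $t_j=6(m_j+m_{j+1})K_j^{-2}$, so that $\sum_jt_j\le T\le1$. For
$f\in\mathcal X\cap E_{K_j}$, apply \eqref{sample} to $e^{-sH}f$ and integrate
over $t_j/2\le s\le t_j/2+1/(4K_j^2)$. Since $4K_j^2\le e^{2m_j}$ and
$(m_j+1)/(4K_j^2)\le t_j/2$, we get
\[
\|e^{-t_jH}f\|\le e^{3m_j}\int_{t_j/2}^{t_j}\|e^{-sH}f\|_\omega\,ds .
\]
For $z\in\mathcal X$ let $f$ be its projection on $E_{K_j}$. Then
$\|e^{-sH}(z-f)\|\le e^{-K_j^2s}\|z\|$, and so
\begin{align*}
\|e^{-t_jH}z\|&\le e^{3m_j}\int_0^{t_j}\|e^{-sH}z\|_\omega\,ds
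+e^{3m_j-K_j^2t_j/2}\|z\|\\
&=e^{3m_j}\int_0^{t_j}\|e^{-sH}z\|_\omega\,ds+e^{-3m_{j+1}}\|z\| .
\end{align*}
Let $T_0=T$ and $T_{j+1}=T_j-t_j$. Applying this to $e^{-T_{j+1}H}z$ gives
\[
e^{-3m_j}\|e^{-T_jH}z\|-e^{-3m_{j+1}}\|e^{-T_{j+1}H}z\|\le
\int_{T_{j+1}}^{T_j}\|e^{-tH}z\|_\omega\,dt .
\]
Summing over $j$ proves \eqref{obs}.

By \eqref{obs}, the linear form
\[
1_\omega e^{-(T-t)H}z\longmapsto-\int_\Omega\rho^\e u^0\,e^{-TH}z\,dx,
\qquad z\in\mathcal X,
\]
is well defined on a subspace of $L^2(\omega\times(0,T))$, with norm at most
$Ce^{3m_0}\|u^0\|$. The Riesz theorem provides a control $v_\e$, obeying the same
bound, for which $u_\e(T)$ is orthogonal to $\mathcal X$.

\step{Second step.}
For (a), take $\mathcal X=E_{\delta/\e}$. By Theorem \ref{spectral} we may take
$m_j=\lceil CK_j\rceil$ for every $j$. Condition \eqref{budget} holds with $T/2$
in place of $T$ if $K_0=C'/T$ with $C'$ large. So a control of norm at most
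$e^{C/T}\|u^0\|$ makes $u_\e(T/2)$ orthogonal to $E_{\delta/\e}$. We then switch
the control off, and the state decays at least at the rate $\delta^2\e^{-2}$.
This proves (a).

For (b), take $\mathcal X=L^2(\Omega)$. Theorem \ref{spectral} and Proposition
\ref{high} allow us to take
\[
m_j=\begin{cases}
\lceil CK_j\rceil&\text{if }K_j\le\delta/\e,\\
\lceil C\alpha^2\e^{-2}+C_\alpha K_j^{4/3}\rceil&\text{if }K_j>\delta/\e .
\end{cases}
\]
The sum of $\e^{-2}K_j^{-2}$ over the indices with $K_j>\delta/\e$ is at most
$2\delta^{-2}$. Therefore
\[
\sum_jm_jK_j^{-2}\le C\alpha^2+C_\alpha'K_0^{-2/3}
\]
uniformly in $\e$. Choose first $\alpha$ small and then $K_0$ large, depending on
$T$ but not on $\e$, so that \eqref{budget} holds. In both cases of the
definition, $m_0\le CK_0^2+C_\alpha K_0^{4/3}$. This bound is independent of
$\e$, and the first step gives (b).
\qed

\begin{remark}
When $A=\mathrm{Id}$, case (i) of Proposition \ref{high} works with $b=0$. It
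gives \eqref{sample} for all $k\ge1$ with $m=\lceil Ck^{4/3}\rceil$, and uses only
the bounds $\mu\le\rho^\e\le\mu^{-1}$. Taking $K_0=CT^{-3/2}$ in the first step
above, we find that $\rho(x)\partial_tu-\Delta u=1_\omega v$ is null controllable
in every dimension, with cost $e^{C/T^2}$ for $T\le1$, for \emph{any} measurable
density between $\mu$ and $\mu^{-1}$. This covers the multidimensional version of
the model of \cite{LZ} without periodicity. For an oscillating conductivity,
Proposition \ref{high} alone gives a cost that blows up as $\e\to0$, and it is
Theorem \ref{spectral} that makes the cost uniform.
\end{remark}

\end{document}
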